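\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Tor}{{\operatorname{Tor}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
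\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\epsilon}{\varepsilon}

\swapnumbers
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Drinfeld modular Jacobians over arbitrary function fields]
{Rational torsion of Drinfeld modular Jacobians\\
over arbitrary function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_0(\fn)$ and $X_1(\fn)$ be the Drinfeld modular curves attached to a global function field of characteristic $p$ and a place $\infty$. With no restriction on the field, the place or the level, we determine the rational torsion of their Jacobians modulo cuspidal divisor classes, at all primes other than $p$. For $X_1(\fn)$ this torsion is always cuspidal. For $X_0(\fn)$ there is an explicit defect: the analogue of Ogg's conjecture holds away from $p$ if and only if the degree of every prime factor of $\fn$ is prime to the degree of $\infty$. We also describe the subgroups of $\mu$-type.
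\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and overview}
Ogg conjectured, and Mazur \cite{Mazur} proved, that the rational torsion of the Jacobian of $X_0(N)$ is generated by the cusps when $N$ is prime. Composite levels were studied by Ohta \cite{Ohta} and Yoo \cite{Yoo}, among others. Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ} have recently settled the problem for $X_0(N)$ and $X_1(N)$ at every level.

Less is known for Drinfeld modular curves. For the ring $\F_q[T]$, P\'al \cite{Pal} treated prime level. Papikian and Wei \cite{PW} treated square free level, and Ho \cite{Ho} prime power level, after inverting $2q(q-1)$. The conjecture for general level is recorded in \cite{Ho2}. Results of this kind are also the starting point for the study of generalized Jacobians by Yamazaki--Yang \cite{YY} and Wei--Yamazaki \cite{WY}.

In this article we solve the problem, away from the characteristic, for every level over every global function field. The answer is not always the expected one: a place $\infty$ of degree greater than one can produce rational torsion points that are not cuspidal. We find all of them.

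\subsection{Main results}\label{sec:main}
Let $F$ be a global function field of characteristic $p$ with constant field $\F_q$. Fix a place $\infty$ of degree $\delta$, and put $Q:=q^\delta$. Let $A\subset F$ be the ring of functions regular outside $\infty$, and $H$ its Hilbert class field. The constant field of $H$ is $\F_Q$.

For a non-zero ideal $\fn\subset A$ (possibly $A$ itself), define
\begin{align*}
K_0&:=\left\{\mat abcd\in \GL_2(\hat A) \mid c\equiv 0 \bmod \fn\right\},\\
K_1&:=\left\{\mat abcd\in K_0 \mid d\equiv 1 \bmod \fn\right\}.
\end{align*}
For $i=0,1$, let $X_i(\fn)$ be the compactified Drinfeld modular curve of level $K_i$. It is a smooth projective curve over $F$ whose field of constants is $H$. Let $J_i$ be its Picard variety over $F$. Thus $J_i(F)$ is the Mordell--Weil group of the Jacobian of the geometrically connected curve $X_i(\fn)/H$. Let $\sC_i\subset J_i(F)$ be the group of classes of $F$-rational divisors of degree zero supported on the cusps. It is finite by a theorem of Gekeler \cite{Gekeler2}.

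\begin{theorem}\label{thm:main1}
We have $J_1(F)_\Tor\otimes\Z[1/p]=\sC_1\otimes\Z[1/p]$.
\end{theorem}

For a prime $\fp$ of $A$ we set
\[ n(\fp):=\frac{q^{\gcd(\deg\fp,\,\delta)}-1}{q-1}. \]

\begin{theorem}\label{thm:main2}
There is an isomorphism
\[
\left(J_0(F)_\Tor/\sC_0\right)\otimes\Z\left[\frac1p\right]
\cong \bigoplus_{\fp\mid\fn}\Z/n(\fp)\Z .
\]
In particular, if $\delta=1$, then every point of $J_0(F)$ of order prime to $p$ belongs to $\sC_0$.
\end{theorem}

\begin{remark}
The extra classes come from modular forms whose character $(A/\fn)^\times\to\F_Q^\times$ does not take values in $\F_q^\times$. For instance, if $\infty$ and $\fn$ are both places of degree two, the quotient is cyclic of order $q+1$.
\end{remark}

\begin{remark}
Let $\widetilde J_i$ be the generalized Jacobian with reduced cuspidal modulus. If $i=1$ or $\delta=1$, the theorems show that the prime-to-$p$ torsion of $\widetilde J_i(F)$ maps into $\sC_i$. This is the input required by the method of \cite{YY, WY}.
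\end{remark}

\begin{remark}
We prove nothing about $p$-primary torsion. Our argument uses Fourier analysis on a pro-$p$ group, and it breaks down with $p$-torsion coefficients.
\end{remark}

\subsection{Shimura subgroup}
Ogg's second conjecture, also proved in \cite{Mazur} and extended by Vatsal \cite{Vatsal}, concerns subgroups of $\mu$-type. We say that a point of $J_i(\bar F)$ of order prime to $p$ is {\it of $\mu$-type} if the Galois group acts on it by the cyclotomic character.

\begin{theorem}\label{thm:main3}
Let $n$ be prime to $p(Q-1)$. Then $J_1[n]$ has no non-zero point of $\mu$-type. Consequently, every point of $\mu$-type in $J_0[n]$ lies in the Shimura subgroup $\ker(J_0\to J_1)$.
\end{theorem}

\subsection{Organization of the paper}
In \S\ref{sec:units} we collect facts on cusps, harmonic cochains and modular units. In \S\ref{sec:jac} we deduce the three theorems from two key results, Theorems \ref{thm:key1} and \ref{thm:key2}.

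The first is proved in \S\ref{sec:pf1} by counting Fourier coefficients. The idea of lowering the level of an Eisenstein form with torsion coefficients goes back to Mazur, and it is used in \cite{Ohta, Yoo, Pal, PW}.

The second is proved in \S\ref{sec:pf2}. It is what allows us to treat the primes dividing $Q-1$. We follow the strategy of Calegari, Dimitrov and Tang \cite{CDT} for the unbounded denominators conjecture: a polynomial bound on the degree of certain covers is played against an exponential supply of them. As in the work of Bost and Charles \cite{BC}, the bound comes from intersection theory.

\section{Modular units}\label{sec:units}

\subsection{Structure of cusps}\label{sec:cusps}
We refer to \cite{Drinfeld, Gekeler} for the basic theory. Let $\A=\A_f\times F_\infty$ be the adele ring. Let $\sO\subset F_\infty$ be the valuation ring and $\pi$ a uniformizer, with $|\pi|=Q^{-1}$. The Haar measure on $F_\infty$ gives $\sO$ volume one. We write $(y)$ for the fractional ideal of $y\in\A_f^\times$, and $|\fa|$ for the norm of a fractional ideal $\fa$. These norms generate $q^\Z$.

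Put $G=\GL_2$. Let $B$ be the upper triangular subgroup and $\nu(x):=\mat1x01$. Let $K(\fm)\subset G(\hat A)$ be the principal congruence subgroup of level $\fm$.

For an open subgroup $K\subset G(\hat A)$, let $Y_K$ be the coarse moduli curve over $F$ and $X_K$ its compactification. With $\Omega=\C_\infty\setminus F_\infty$ we have
\[ Y_K(\C_\infty)=G(F)\backslash (\Omega\times G(\A_f))/K. \]
Here $(z,g)$ corresponds to the lattice
\[ \Lambda=\{\lambda_1z+\lambda_2 \mid (\lambda_1,\lambda_2)\in F^2\cap \hat A^2g^{-1}\}, \]
whose exponential function is denoted by $e_\Lambda$. The Galois group permutes the geometric components transitively. The {\it identity component} is the quotient of $\Omega\times\{1\}$ by $G(F)\cap K$. We write $\Gamma_i$ and $\Gamma(\fm)$ for this group when $K=K_i$ and $K=K(\fm)$.

The geometric cusps are indexed by $B(F)\backslash G(\A_f)/K$. Let $[g]$ be the cusp of $g$. Suppose that $K=K(\fm)$ with $\fm\ne A$, and that $g$ is diagonal. Then the stabilizer of the cusp consists of the translations by a fractional ideal $\ft$. By Hayes \cite{Hayes}, there is $\xi\in\C_\infty^\times$ such that the rank one Drinfeld module with lattice $\xi\ft$ has coefficients integral over $A$, and roots of unity as leading coefficients. We call
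\[ t:=e_{\xi\ft}(\xi z)^{-1} \]
a {\it normalized parameter}. We use two standard consequences of Tate uniformization \cite[\S\S7, 9]{Drinfeld}, \cite{PT}.

\begin{itemize}
\item[(T1)] The Galois orbit of $[g]$ is $\{[\diag(1,y)g]\mid y\in\A_f^\times\}$. A normalized parameter is a formal parameter defined over a finite extension of $F$, and its conjugates are again normalized parameters. A modular form defined over $F$ has the same order at conjugate cusps.
\item[(T2)] At every place not above $\infty$, a normalized parameter identifies the open disc $|t|<1$ with a neighborhood of the cusp in $X_{K(\fm)}$.
\end{itemize}

When $K=K_1$, let $\Cl(\fm)$ be the ray class group of $A$ modulo $\fm$. When $K=K_0$, put $\Cl(\fm):=\Pic(A)$ for all $\fm$. In both cases it is a quotient of $\A_f^\times/F^\times$.

\begin{lemma}\label{lem:cusps}
Let $K=K_i$.
\begin{enumerate}
\item The number of closed points of $X_K\setminus Y_K$ is $s:=\sum_{\fd\mid\fn}\#\Cl(\fn/\fd)$.
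\item We have $J_i(F)_\Tor/\sC_i\cong\Pic(Y_K)_\Tor$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (T1), the map $g\mapsto g^{-1}\binom10$ identifies the closed cusps with the orbits of $F^\times K$ on $G(\A_f)\binom10$. The orbits of $\A_f^\times K$ are indexed by $\fd\mid\fn$, where $\fd$ is the greatest common divisor of $\fn$ and the second entry of a unimodular representative. The cusps with a given $\fd$ form a torsor under $\Cl(\fn/\fd)$. This proves (1).

The cusp $[\mat0110]$ has at most $\#\Pic(A)$ conjugates, so it is an $H$-rational point. Hence $\Pic(Y_K)=J_i(F)/\sC_i$, and (2) follows because $\sC_i$ is finite.
\end{proof}

\subsection{Harmonic cochains}
By a {\it form} of weight $k\in\Z$ and level $K$ we mean a meromorphic modular form defined over $F$. It gives a right $K$-invariant function on $\Omega\times G(\A_f)$ such that
\[ f(\gamma z,\gamma g)=(cz+d)^kf(z,g) \quad\text{for } \gamma=\mat abcd\in G(F). \]
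Let $R_K$ be the group of non-zero forms of all weights modulo constants. Let $U_K\subset R_K$ be the subgroup of forms without zeros or poles on $\Omega\times G(\A_f)$.

For example, a non-zero $\fm$-torsion point gives an element $e_x\in U_{K(\fm)}$ of weight $-1$. For a non-constant $a\in A$, fixed from now on, the discriminant
\[ \Delta:=a\prod_{0\ne x\in a^{-1}\Lambda/\Lambda}e_\Lambda(x)^{-1} \]
is an element of $U_{G(\hat A)}$ of weight $|a|^2-1$. Since $\sC_i$ is finite, $U_{K_i}$ is free of rank $s$.

Let $\sT$ be the Bruhat--Tits tree. Its vertices are the discs $x+\pi^j\sO$. Let $e(x,j)$ be the edge from $x+\pi^j\sO$ to $x+\pi^{j-1}\sO$. It corresponds to the annulus $Q^{-j}<|z-x|<Q^{1-j}$. For a unit $f$ on $\Omega$, let $r(f)(e(x,j))$ be the integer $m$ such that $|f|/|z-x|^m$ is constant on this annulus. Then $r(f)$ is a harmonic function on oriented edges, and it vanishes only if $f$ is constant \cite{vdP}.

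Let $n$ be prime to $p$. If $f$ is meromorphic and all its orders on $\Omega$ are divisible by $n$, then $r(f)$ is defined modulo $n$. By \cite[\S10]{Drinfeld}, $r$ identifies $H^1(\Omega,\mu_n)$ with the $\Z/n\Z$-valued harmonic functions on edges, on which the Galois group of $F_\infty$ acts trivially. In particular, $f$ is an $n$-th power on $\Omega$ if and only if $r(f)\equiv0\bmod n$.

Let $M$ be a $\Z[1/p]$-module. A {\it cochain} of weight $k\in M$ is an $M$-valued function $\varphi(e,g)$, harmonic in $e$ and right invariant under an open subgroup of $G(\A_f)$, such that
\begin{equation}\label{eq:cochain}
\varphi(\gamma e,\gamma g)=\varphi(e,g)+r(cz+d)(e)\cdot k \qquad(\gamma\in G(F)).
\end{equation}
Right translates of cochains are cochains of the same weight.

Put $\D:=\Q/\Z[1/p]$. Let $V_K\subset R_K\otimes\D$ consist of the elements $f\otimes\frac1n$ such that all orders of $f$ on $\Omega\times G(\A_f)$ are divisible by $n$. It contains $U_K\otimes\D$. The rule $r(f\otimes\frac1n):=r(f)/n$ defines a homomorphism from $V_K$ to the $\D$-valued cochains.

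\subsection{Fourier coefficients}
Fix a non-trivial character $\psi:\A/F\to\Z[\zeta_p]^\times$. For a cochain $\varphi$, the function $x\mapsto\varphi(e(x_\infty,j),\nu(x_f)g)$ is locally constant on the pro-$p$ group $\A/F$. We define
\[ W(g):=Q^j\int_{\A/F}\varphi(e(x_\infty,j),\nu(x_f)g)\,\psi(-x)\,dx\in M\otimes\Z[\zeta_p] \]
for any $j$ with $\psi(\pi^j\sO)=1$. By harmonicity it does not depend on $j$. We have $W(\nu(x)g)=\psi(x)W(g)$, and $W$ is invariant under the scalars in $F^\times$. As $\varphi$ is invariant under $B(F)$, the Fourier coefficient of index $\lambda\in F^\times$ is either zero or a power of $Q$ times $W(\diag(\lambda,1)g)$.

\begin{lemma}\label{lem:kirillov}
Let $x\in\A_f$. If $W(g\nu(x))=W(g)$ for all $g\in B(\A_f)$, then $\varphi$ is right invariant under $\nu(x)$.
\end{lemma}
\begin{proof}
Put $\varphi'(e,g)=\varphi(e,g\nu(x))-\varphi(e,g)$. For $g\in B(\A_f)$ all its Fourier coefficients vanish, including the constant one, since $g$ normalizes $\nu(\A_f)$. Now $\varphi'$ has weight zero, so it is invariant under $G(F)$. Since $G(F)B(\A_f)$ is dense in $G(\A_f)$, we get $\varphi'=0$.
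\end{proof}

Let $\ft_0$ be the largest fractional ideal with $\psi(\ft_0\hat A)=1$. If $\varphi$ is right invariant under $\nu(\hat A)$ and $\diag(\hat A^\times,1)$, we put
\[ \hat\varphi(\fm,u):=W(\diag(y,1)u) \qquad(u\in\A_f^\times/F^\times,\ (y)=\fm\ft_0). \]
This vanishes unless $\fm$ is integral. It does not change if $y$ is multiplied by an element of $\F_p^\times$. Hence it is fixed by the automorphisms of $\Z[\zeta_p]$, and it belongs to $M$. With $g=\diag(y,1)u$ and $\fm$ integral, $\hat\varphi(\fm,u)$ is the mean value of
\begin{equation}\label{eq:mean}
Q^j\varphi(e(x,j),g)\,\psi(-x) \quad\text{over } x\in F_\infty/(y).
\end{equation}

\subsection{Discriminant functions}
Let $E:=r(\Delta)/(|a|^2-1)$. Given $e(x,j)$ and $g$, we count vectors $(\lambda_1,\lambda_2)\in F^2\cap\hat A^2g^{-1}$ by
\begin{align*}
b_m&:=\#\{|\lambda_1|\le Q^m,\ |\lambda_1x+\lambda_2|\le Q^{m+1-j}\},\\
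s_m&:=\#\{0<|\lambda_1|\le Q^m,\ |\lambda_1x+\lambda_2|\le|\lambda_1|Q^{-j}\}.
\end{align*}
Clearly $q-1$ divides $s_m$. For large $m$, the Riemann--Roch theorem shows that $b_m$ is a power of $q$, independent of $x$, which depends on $g$ only through $\det g$.

\begin{lemma}\label{lem:disc}
${}$
\begin{enumerate}
\item For large $m$, we have $E(e(x,j),g)=s_m-b_m/(Q+1)$.
\item All the $\hat E(\fm,u)/(q-1)$ lie in $\Z[1/p]$. For $\fm=A$, this function of $u$ is a power of $q$ times the characteristic function of one class in $\Pic(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On the annulus of $e(x,j)$ we have
\[ |\lambda_1z+\lambda_2|=\max(|\lambda_1||z-x|,\ |\lambda_1x+\lambda_2|). \]
Thus $b_m$ counts the $\lambda\in\Lambda$ with $|\lambda|\le Q^{m+1-j}$, and $s_m$ is the sum of $r(\lambda)$ over the non-zero ones. For large $m$, the factors of the product defining $e_\Lambda$ with larger $\lambda$ have absolute value one at a fixed set of representatives of $a^{-1}\Lambda/\Lambda$. Writing $|a|=Q^h$, we obtain
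\[ r(\Delta)=|a|^2s_m-s_{m+h}. \]
By Riemann--Roch, $s_{m+1}-s_m=(Q-1)b_m$ and $b_{m+1}=Q^2b_m$. This gives (1).

(2) Only $s_m$ contributes to \eqref{eq:mean}, whence the first claim. For the second, the lattice is $\fa\oplus\fb$ with $\fa=(yu)^{-1}$ and $\fb=\ft_0\fa$. The contribution of a non-zero $\lambda_1\in\fa$ to $s_m$ is periodic under $\lambda_1^{-1}\fb\supset\ft_0$. Its contribution to \eqref{eq:mean} is therefore zero unless $\lambda_1$ generates $\fa$, and in that case it is $1/\covol(\ft_0)$. A principal ideal has $q-1$ generators.
\end{proof}

\section{Jacobian varieties}\label{sec:jac}

\subsection{Key results}

\begin{theorem}\label{thm:key1}
For $K=K_0$ and $K=K_1$, we have $V_K=U_K\otimes\D+\ker(r)$.
\end{theorem}

\begin{theorem}\label{thm:key2}
Let $\fm\ne A$, and let $n$ be prime to $p$. Suppose that the pull-back of $\epsilon\in H^1(X_{K(\fm),\bar F},\Z/n\Z)$ to $\Omega\times G(\A_f)$ vanishes for every $F$-embedding $\bar F\to\C_\infty$. Then $\epsilon=0$.
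\end{theorem}

These are proved in \S\ref{sec:pf1} and \S\ref{sec:pf2}. We assume them in the rest of this section.

\subsection{Factors of automorphy}
Let $K=K_i$ and $\Gamma=\Gamma_i$. We identify a form of level $K$ with its restriction to the identity component. Call a meromorphic function $\theta$ on $\Omega$ a {\it root} if $\theta^n\in R_K$, up to a constant, for some $n$ prime to $p$. It has {\it type} $(k,\chi,m)$ if
\begin{equation}\label{eq:type}
\theta(\gamma z)=(cz+d)^k\chi(d)(\det\gamma)^m\,\theta(z) \qquad(\gamma\in\Gamma).
\end{equation}
Here $k\in\Z$, $\chi$ is a character of $(A/\fn)^\times$, and $m\in\Z/(q-1)\Z$. For $i=1$ we always take $\chi=1$.

A root of type $(k,1,0)$ belongs to $R_K$ up to a constant. Indeed, it is a modular form over $\C_\infty$, and a function on a geometrically integral variety that is geometrically an $n$-th power is a constant times an $n$-th power.

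We shall use one more elementary fact. For $\fm\subset\fn$ with $\fm\ne A$, the kernel of $\gamma\mapsto(d\bmod\fn,\det\gamma)$ in $\Gamma/\Gamma(\fm)$ is generated by elements of $p$-power order. Hence
\begin{equation}\label{eq:char}
\text{every character }\Gamma/\Gamma(\fm)\to\C_\infty^\times\text{ has the form }\chi(d)(\det\gamma)^m.
\end{equation}

\begin{lemma}\label{lem:root}
If $f\otimes\frac1n\in V_K$ lies in $\ker(r)$, then $f=\theta^n$ for a root $\theta$ having a type.
\end{lemma}
\begin{proof}
The function $f$ is an $n$-th power on each copy of $\Omega$. By \eqref{eq:cochain}, its weight is $nk$ for an integer $k$. Choose $\fm\subset\fn$ with $\fm\ne A$. Then $fe_x^{nk}$ is a rational function on $X_{K(\fm)}$. Its Kummer class is given by characters of order prime to $p$, so it is unramified at the cusps, whose stabilizers are $p$-groups. The class is Galois invariant in $H^1(X_{K(\fm),\bar F},\mu_n)$, so it vanishes by Theorem \ref{thm:key2}. Therefore an $n$-th root $\theta$ of $f$ has weight $k$ and a character trivial on $\Gamma(\fm)$. Now apply \eqref{eq:char}.
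\end{proof}

We call a type {\it trivial} if it is the type of a root without zeros or poles on $\Omega$. The trivial types form a group. Let $N_\fp:(A/\fp)^\times\to\F_q^\times$ be the norm.

\begin{lemma}\label{lem:trivial}
The following types are trivial:
\begin{enumerate}
\item $(-q-1,1,1)$, and hence $(q^2-1,1,0)$;
\item $(Q+1,1,-1)$, and hence $(Q-q,1,0)$;
\item $(-\frac{|\fp|-1}{q-1},N_\fp,0)$, if $i=0$ and $\fp\mid\fn$;
\item $(-1,1,0)$, if $i=1$ and $\fn\ne A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L\subset(F/A)^2$ be a finite $\Gamma$-stable $\F_q$-subspace with basis $x_1,\dots,x_h$. The Moore determinant $\det(e_{x_u}^{q^{v-1}})_{u,v}$ has weight $-(q^h-1)/(q-1)$ and character $\det_{\F_q}(\gamma|L)$. Its $(q-1)$-th power is $\pm\prod_{0\ne x\in L}e_x$.

Taking $L=0\oplus\fp^{-1}/A$ gives (3). Taking $L=(\fa^{-1}/A)^2$ gives the type $\tau_\fa=(-\frac{|\fa|^2-1}{q-1},1,\deg\fa)$. If $\deg\fa'=\deg\fa+1$, then $\tau_{\fa'}-q^2\tau_\fa$ is the type in (1). Part (4) is given by the marked torsion point.

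By Lemma \ref{lem:disc}, $(Q+1)E$ is integral. Lemma \ref{lem:root} at level one gives a root $\Theta$ of $\Delta$ with $r(\Theta)=(Q+1)E$, of type $(Q+1,1,m)$ for some $m$. On the annulus of $e(0,j)$, the function $\Theta$ is a constant times $z^{r(\Theta)}(1+w(z))$ with $|w|<1$. Applying $\diag(\zeta,1)$ with $\zeta\in\F_q^\times$, we find $m\equiv r(\Theta)\equiv-1\bmod (q-1)$. This proves (2).
\end{proof}

Put $\sX:=\Hom((A/\fn)^\times,\F_Q^\times)$ and $\sX_0:=\Hom((A/\fn)^\times,\F_q^\times)$. The group $\sX_0$ is generated by the $N_\fp$, and
\begin{equation}\label{eq:X}
\sX/\sX_0\cong\bigoplus_{\fp\mid\fn}\Z/n(\fp)\Z.
\end{equation}

\begin{lemma}\label{lem:chi}
Let $i=0$, and let $\theta$ be a root of type $(k,\chi,m)$. Then $\chi\in\sX$. If $\theta$ has no zeros or poles on $\Omega$, then $\chi\in\sX_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:trivial} (1) we may assume $m=0$. Then $\theta\in R_{K_1}$ up to a constant. The diamond operators are defined over $H$, so the values of $\chi$ are roots of unity in $H$. Hence $\chi\in\sX$.

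Suppose now that $\theta\in U_{K_1}$. Then $r(\theta)$ is integral and lies in $r(U_{K_0})\otimes\Q$. Let $E_1,\dots,E_s$ be the right translates of $E$ by the elements $u\diag(1,d)$. Here $(d)$ runs over the divisors of $\fn$, and $(u)$ over integral representatives of $\Pic(A)$. By Lemma \ref{lem:disc} (2), the matrix of the coefficients $\hat E_h(\fd,u)/(q-1)$ with $\fd\mid\fn$ is triangular in a suitable order, and invertible over $\Z[1/p]$. So the $E_h$ form a basis of $r(U_{K_0})\otimes\Q$, and
\[ p^w(q-1)r(\theta)\in\textstyle\sum_h\Z E_h \quad\text{for some } w\ge0. \]

Each $E_h$ comes from the discriminant $\Delta'$ of a lattice $\Lambda'\supset\Lambda$. Let $\beta\in U_{K_0}$ be the leading coefficient of the corresponding isogeny. Then $\beta\Delta^{[\Lambda':\Lambda]}=\Delta'\beta^{|a|^2}$, so $E_h\in\Z E+r(U_{K_0})$. Thus
\[ p^w(q-1)r(\theta)=NE+r(\beta') \quad\text{with } N\in\Z,\ \beta'\in U_{K_0}. \]
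Since $NE$ is integral, Lemma \ref{lem:disc} (1) shows that $Q+1$ divides $N$. Hence $\theta^{p^w(q-1)}$ is a constant times $\Theta^{N/(Q+1)}\beta'$. Comparing types gives $\chi^{q-1}=1$.
\end{proof}

\subsection{Proofs of the main results}
Let $D$ be a divisor on $Y_K$ whose class has order prime to $p$, say $nD=\operatorname{div}(f)$ on $Y_K$. Then $f\otimes\frac1n\in V_K$. By Theorem \ref{thm:key1}, after replacing $n$ by a multiple and $f$ by the corresponding power, there is $\beta\in U_K$ with $r(f\beta\otimes\frac1n)=0$. Lemma \ref{lem:root} gives a root $\theta_D$, having a type, whose divisor is the pull-back of $D$ to $\Omega$.

The type of $\theta_D$ is well defined modulo trivial types. It is trivial if and only if $D$ is principal, because a root of type $(0,1,0)$ is a rational function on $Y_K$ up to a constant. We obtain an injection
\begin{equation}\label{eq:inj}
\Pic(Y_K)_\Tor\otimes\Z[1/p]\hookrightarrow\{\text{types}\}/\{\text{trivial types}\}.
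\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Call a type {\it admissible} if the factor in \eqref{eq:type} equals $1$ whenever $\gamma z=z$. A root with a type has admissible type if and only if its divisor is a pull-back from $\Gamma_0\backslash\Omega$. The stabilizer of a point of $\Omega$ is $\F_q^\times$ or $\F_{q^2}^\times$. The latter occurs exactly when
\begin{equation}\label{eq:ell}
\delta \text{ is odd, and } \deg\fp \text{ is even for all } \fp\mid\fn.
\end{equation}
Indeed, these are the conditions for $A\otimes\F_{q^2}$ to be a lattice in $\C_\infty$ and to have an ideal with quotient $A/\fn$.

By Lemma \ref{lem:chi}, taking the character of $\theta_D$ defines a homomorphism
\[ \Pic(Y_{K_0})_\Tor\otimes\Z[1/p]\to\sX/\sX_0. \]
In view of Lemma \ref{lem:cusps} and \eqref{eq:X}, we must show that it is bijective.

Suppose that $D$ is in the kernel. By Lemma \ref{lem:trivial} (1), (3), we may assume that $\theta_D$ has type $(k,1,0)$. This type is admissible. If \eqref{eq:ell} holds, then $q^2-1$ divides $k$, and the type is trivial. Otherwise $q-1$ divides $k$, and either $\delta$ is even or some $\fp\mid\fn$ has odd degree. Accordingly $q-1$ equals $\gcd(q^2-1,Q-q)$ or $\gcd(q^2-1,|\fp|-1)$. The type is again trivial by Lemma \ref{lem:trivial}. Injectivity follows from \eqref{eq:inj}.

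Let $\chi\in\sX$. We claim that $(k,\chi,0)$ is admissible for some $k$. If \eqref{eq:ell} fails, the only condition concerns the scalars $\F_q^\times$, and it can be met. If \eqref{eq:ell} holds, then $\gcd(q^2-1,Q-1)=q-1$. So the restriction of $\chi$ to $\F_{q^2}^\times$ is the same for all $\F_q$-algebra maps $\F_{q^2}\to A/\fn$. It suffices to choose $k$ such that this restriction is $\zeta\mapsto\zeta^{-k}$.

By Hilbert's Theorem 90 there is $\theta\in R_{K_1}$ of weight $k$ and character $\chi$. Its divisor is the pull-back of a divisor $D$ on $Y_{K_0}$. The class of $D$ is killed by $(q^2-1)(Q-1)$, by Lemma \ref{lem:trivial} (1). This proves surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
If $\fn=A$, this is a case of Theorem \ref{thm:main2}. Otherwise every type is trivial by Lemma \ref{lem:trivial} (1), (4), and we conclude by \eqref{eq:inj}.
\end{proof}

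\begin{proof}[Proof of Theorem \ref{thm:main3}]
Let $\epsilon\in J_1[n]=H^1(X_{K_1,\bar F},\mu_n)$ be of $\mu$-type. A Frobenius element at $\infty$ multiplies $\epsilon$ by $Q$ and acts trivially on $H^1(\Omega,\mu_n)$. Hence $\epsilon$ vanishes on each copy of $\Omega$. So do its conjugates, being multiples of $\epsilon$. By Theorem \ref{thm:key2} and \eqref{eq:char}, the restriction of $\epsilon$ to the identity component is given by a power of $\det$. It is trivial because $n$ is prime to $q-1$. The other components are treated by Galois conjugation.
\end{proof}

\section{Proof of Theorem \ref{thm:key1}}\label{sec:pf1}

\subsection{Eisenstein property}
Let $v$ be a prime of $A$ with uniformizer $\varpi$. On functions of $g$ that are right invariant under $G(A_v)$, define $S_v\varphi(g)=\varphi(g\varpi)$ and
\[ T_v\varphi(g)=\varphi\left(g\mat100\varpi\right)+\sum_{b\in A/v}\varphi\left(g\mat\varpi b01\right). \]
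We use the same notation for the multiplicative action on forms.

\begin{lemma}\label{lem:eis}
Let $\varphi\in r(V_K)$. Then $T_v\varphi=|v|\varphi+S_v\varphi$ for almost all $v$.
\end{lemma}
\begin{proof}
We may pull back to a level $K(\fm)$ with $\fm\neq A$. Every form is then a power of $e_x$ times a rational function, and we treat the two factors separately.

Let $\Lambda'$ run over the lattices containing $\Lambda$ with quotient $A/v$. Comparing zeros and leading terms gives $\prod_{\Lambda'}e_{\Lambda'}=e_\Lambda^{|v|}\,e_{v^{-1}\Lambda}$. This is the required relation for $e_x$.

Let $f$ be a rational function with $f\otimes\frac1n\in V_{K(\fm)}$. Modulo a good prime $v$, one of the $v$-isogenies from an ordinary Drinfeld module $\phi$ is the Frobenius. The other $|v|$ have a common target, whose Frobenius twist is $\phi/\phi[v]$. Hence $T_vf$ and $f^{|v|}S_vf$ have the same reduction. For almost all $v$, specialization is injective on $H^1(Y_{K(\fm),\bar F},\mu_n)$. So the quotient of these functions is geometrically an $n$-th power.
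\end{proof}

In terms of Fourier coefficients, the lemma says that for integral $\fm$
\begin{equation}\label{eq:rec}
|v|\hat\varphi(\fm v,u)+\hat\varphi(\fm v^{-1},u\varpi)
=|v|\hat\varphi(\fm,u)+\hat\varphi(\fm,u\varpi).
\end{equation}

\subsection{Lowering the level}

\begin{lemma}\label{lem:lower}
Let $\varphi\in r(V_K)$, and let $\fd$ be minimal for divisibility among the ideals with $\hat\varphi(\fd,\cdot)\ne0$. Then $\fd\mid\fn$, and $\hat\varphi(\fd,\cdot)$ factors through $\Cl(\fn/\fd)$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be a finite set of primes, containing those dividing $\fn\fd$, outside which \eqref{eq:rec} holds. Write $\fm_\Sigma$ for the $\Sigma$-part of $\fm$. By \eqref{eq:rec},
\begin{equation}\label{eq:sigma}
\hat\varphi(\fm_\Sigma,\cdot)=0\quad\text{implies}\quad\hat\varphi(\fm,\cdot)=0.
\end{equation}

Fix $v\in\Sigma$, and put $j=\ord_v\fd$ and $h=\ord_v\fn$. For another prime $w$ and $m\ge0$, averaging over the right translates by $\nu(w^{-m}A_w)$ keeps the coefficients with $\ord_w\fm\ge m$ and kills the rest. Taking differences of such averages, we obtain a cochain $\varphi'$ which keeps exactly the coefficients with $\ord_w\fm=\ord_w\fd$ for all $w\in\Sigma\setminus\{v\}$. It is still invariant under the $v$-component of $K$, and $\hat\varphi'(\fd,\cdot)=\hat\varphi(\fd,\cdot)$.

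By \eqref{eq:sigma} and the minimality of $\fd$, the coefficients of $\varphi'$ vanish unless $\ord_v\fm\ge j$. Lemma \ref{lem:kirillov} shows that $\varphi'$ is invariant under $\nu(v^{-j}A_v)$. It is also invariant under $\mat10c1$ for $c\in v^hA_v$.

If $j>h$, these two groups generate $\SL_2(F_v)$. Then all coefficients of $\varphi'$ vanish, a contradiction. Hence $j\le h$. For a unit $u=1+bc$ we have
\[ \mat1b01\mat10c1=\mat10{c/u}1\mat u00{1/u}\mat1{b/u}01. \]
So $\varphi'$ is invariant under $\diag(u,u^{-1})$ for every $u\in A_v^\times$ with $u\equiv1\bmod v^{h-j}$. Being invariant under $\diag(A_v^\times,1)$, it is invariant under the scalars $u$ as well. As $v\in\Sigma$ was arbitrary, the lemma follows. (For $K=K_0$, all scalars in $\hat A^\times$ lie in $K$.)
\end{proof}

Let $V^0\subset V_K$ be the subgroup of elements whose cochain has $\hat\varphi=0$. Order the divisors of $\fn$ compatibly with divisibility, and filter $V_K/V^0$ by the vanishing of the successive $\hat\varphi(\fd,\cdot)$. By Lemma \ref{lem:lower}, the filtration ends with zero, and the graded piece of $\fd$ embeds in the $\D$-valued functions on $\Cl(\fn/\fd)$. Therefore
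\begin{equation}\label{eq:count}
\dim_{\F_\ell}(V_K/V^0)[\ell]\le s \quad\text{for every prime } \ell\ne p.
\end{equation}

\subsection{Constant cochains}

\begin{lemma}\label{lem:const}
The group $r(V^0)$ is cyclic of order $(q-1)(Q+1)$, and it is contained in $r(U_K\otimes\D)$.
\end{lemma}
\begin{proof}
Let $\varphi\in r(V^0)$ have weight $k$. By Lemma \ref{lem:kirillov} it is right invariant under $\nu(\A_f)$. It is also invariant under an open subgroup, hence under $\SL_2(\A_f)$. Its Fourier expansion reduces to the constant term, so by harmonicity
\[ \varphi(e(x,j),g)=Q^{-j}\alpha(\det g) \]
for a function $\alpha:\A_f^\times\to\D$.

Pull back to a level $K(\fm)$. At the cusp $[\diag(1,y)]$ we have $\ft=\fm(y)^{-1}$, and $r(t)(e(0,j))=-Q^{-j}/\covol(\ft)$ for $j\ll0$. By (T1), the order of a form at this cusp is independent of $y$. Hence $\alpha(y)=|(y)|\,\alpha(1)$.

The map $z\mapsto-1/z$ sends $e(0,1)$ to the opposite of $e(0,0)$. So \eqref{eq:cochain} gives $(1+Q^{-1})\alpha(y)=-k$ for all $y$. It follows that $(q-1)(Q+1)\alpha(1)=0$. Thus $r(V^0)$ is cyclic of order dividing $(q-1)(Q+1)$.

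On the other hand, $E/(q-1)$ defines an element of $r(U_K\otimes\D)$. By Lemma \ref{lem:disc} it lies in $r(V^0)$ and has order $(q-1)(Q+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key1}]
The group $U_K$ is free of rank $s$ and $r$ is injective on it. So $r$ has finite kernel on $U_K\otimes\D$. By Lemma \ref{lem:const}, the image of $U_K\otimes\D$ in $V_K/V^0$ is isomorphic to $\D^s$. It is divisible, hence a direct summand, and \eqref{eq:count} shows that its complement is zero. Thus $V_K=U_K\otimes\D+V^0$. A second use of Lemma \ref{lem:const} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:key2}}\label{sec:pf2}

A non-zero class has a multiple of prime order, so we may assume that $n=\ell$ is a prime. Let $\sS_\fm$ be the group of classes satisfying the hypothesis of the theorem. It is Galois stable. It therefore suffices to show that its restriction $\bar\sS_\fm$ to the identity component vanishes. We regard $\bar\sS_\fm$ as a subspace of $\Hom(\Gamma(\fm),\F_\ell)$.

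\subsection{A bound for the degree}

\begin{proposition}\label{prop:bound}
There is a constant $C$, depending only on $A$, such that $\#\bar\sS_\fm\le|\fm|^C$ whenever $|\fm|\ge C$.
\end{proposition}
\begin{proof}
Let $X$ be the identity component of $X_{K(\fm),\bar F}$. Let $X'\to X$ be the connected abelian \'etale cover defined by $\bar\sS_\fm$. Its degree is $N:=\#\bar\sS_\fm$, and we may assume $N>1$. Choose a point $P\in X'$ above the cusp $[1]$, and a normalized parameter $t$ at $[1]$. Then $t$ is a parameter at $\sigma P$ for every covering transformation $\sigma$. Let $L/F$ be a finite extension over which all these objects are defined.

Let $\sigma\ne1$, and let $w$ be a place of $L$. On the Berkovich curve of $X'$ at $w$ there is a function $G_w$, unique up to a constant and harmonic outside $P$ and $\sigma P$, such that
\[ G_w=-\log|t|_w+\gamma \ \text{ near } P,\qquad G_w=\log|t|_w-\gamma' \ \text{ near } \sigma P. \]
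Put $\sE_w(\sigma):=\gamma+\gamma'$. N\'eron's decomposition of the canonical height, for divisors with common support and chosen parameters, reads
\begin{equation}\label{eq:neron}
\sum_w n_w\,\sE_w(\sigma)=-\hat h(P-\sigma P)\le0,
\end{equation}
where the $n_w>0$ are the weights in the product formula (see \cite[\S5]{Gross}, \cite{Zhang}). This is the Hodge index theorem on a regular model of $X'$. We shall show that the sum of the left hand side over $\sigma$ is positive if $N$ is large.

\smallskip
{\it Step 1: the places $w\nmid\infty$.}
An \'etale Galois cover of degree prime to $p$ is geometrically trivial over an open disc. By (T2), the points $P$ and $\sigma P$ are thus the centers of two disjoint discs $|t|_w<1$. The values of $G_w$ at their boundaries are $\gamma$ and $-\gamma'$. The maximum principle on the complement gives $\sE_w(\sigma)\ge0$.

\smallskip
{\it Step 2: the places $w\mid\infty$.}
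By (T1), the cusp becomes $[g]$ with $g=\diag(1,y)$, and we may take $y$ in a fixed compact set. The curve $X$ becomes the compactification of $\Gamma\backslash\Omega$, where $\Gamma=G(F)\cap gK(\fm)g^{-1}\subset\SL_2(F)$. By hypothesis, $X'$ corresponds to a normal subgroup $\Gamma'$ of index $N$. The subgroup $\Gamma'$ contains all unipotent elements and all vertex stabilizers of $\Gamma$, as these are $p$-torsion.

The upper right and lower left entries of elements of $\Gamma$ lie in $\ft=\fm(y)^{-1}$ and $\fc=\fm(y)$. As $|\fm|$ is large, their non-zero elements have absolute value $>1$. There is a power $M$ of $Q$, with $M=O(|\fm|)$, which bounds the covolumes and the covering radii of $\ft$ and $\fc$.

For a vertex $z=x+\pi^j\sO$, put $\IM z:=Q^{-j}$. This function is harmonic on $\sT$. If $\gamma\in\Gamma$ is not a translation, then
\begin{equation}\label{eq:im}
\IM(z)\IM(\gamma z)\le|c|^{-2}<1.
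\end{equation}
For $\IM z$ large, we have $-\log|t|=\kappa\IM z+\kappa_0$ with constants $\kappa>0$ and $\kappa_0$. The leading coefficients of the rank one module defining $t$ are roots of unity. So replacing $z$ by $az$ multiplies $-\log|t|$ by $|a|$, and it follows that $\kappa_0=0$.

The skeleton of $X'$, with a ray for each cusp, is $\Gamma'\backslash\sT$. We regard it as an electrical network, the resistance of an edge being the order of its stabilizer. Harmonic functions on this network pull back to harmonic functions on $\sT$.

Let $\tau\le1$ be a power of $Q$. Let $\sD_\tau$ and $\bar\sD_\tau$ be the images in $\Gamma'\backslash\sT$ of the vertex sets $\{\IM>\tau\}$ and $\{\IM\ge\tau\}$. Each is the union of a finite set and the ray of $P$. Let $G_\tau\ge0$ be the function that vanishes outside $\sD_\tau$, is harmonic on $\sD_\tau$, and has the form $\kappa\IM+\gamma_\tau$ far out on this ray. Short-circuiting all vertices outside $\sD_\tau\cup\sigma\sD_\tau$ can only decrease effective resistance. Therefore
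\begin{equation}\label{eq:rayleigh}
\sE_w(\sigma)\ge2\gamma_\tau \quad\text{if } \bar\sD_\tau\cap\sigma\bar\sD_\tau=\emptyset.
\end{equation}

\smallskip
{\it Step 3: a lower bound for $\gamma_\tau$.}
The function $G_\tau-\kappa\IM$ on $\ft\backslash\{\IM\ge\tau\}$ is bounded, and it is harmonic where $\IM>\tau$. By the maximum principle, $G_\tau\ge\kappa(\IM-\tau)$ there. The mean values of a harmonic function on the level sets of $\IM$ form an affine function of $\IM$, and in our case they are bounded. Hence
\[ \gamma_\tau=(\text{mean value of }G_\tau\text{ on }\{\IM=\tau\})-\kappa\tau. \]
In particular $\gamma_1\ge-\kappa$.

Now let $R$ be the least power of $Q$ with $R\ge8M^2$, and put $\tau=R^{-2}$. There are at least $R/2M$ elements $c\in\fc$ with $|c|=R$. The matrix $\mat10c1\in\Gamma'$ sends the vertex $\sO$ to the disc with center $1/c$ and radius $\tau$. These discs are distinct modulo $\ft$, and each has mass at least $\tau/M$ in $F_\infty/\ft$. At each of them $G_\tau$ takes the value $G_\tau(\sO)\ge\kappa/2$. Thus
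\[ \gamma_\tau\ge\kappa\left(\frac1{4M^2R}-\frac1{R^2}\right)\ge\frac\kappa{R^2}. \]

\smallskip
{\it Step 4: conclusion.}
By \eqref{eq:im}, the condition in \eqref{eq:rayleigh} holds for $\tau=1$ and every $\sigma\ne1$. So $\sE_w(\sigma)\ge-2\kappa$ in all cases.

Suppose that the condition fails for $\tau=R^{-2}$. Then a lift of $\sigma$ to $\Gamma$ maps one vertex with $\IM\ge R^{-2}$ to another. By \eqref{eq:im}, both have $\IM\le R^2$. There are $M^{O(1)}$ such vertices modulo $\ft$, and the pair determines $\sigma$. So the condition fails for at most $N_0=M^{O(1)}$ elements $\sigma$, uniformly in $w$. We obtain
\[ \sum_{\sigma\ne1}\sE_w(\sigma)\ge2\kappa\left(\frac{N-1-N_0}{R^2}-N_0\right). \]
Together with Step 1 and \eqref{eq:neron}, this forces $N\le1+N_0+N_0R^2=M^{O(1)}$.
\end{proof}

\subsection{Congruence property}
The group $\SL_2(F)$ acts by conjugation on $\varinjlim_\fm\Hom(\Gamma(\fm),\F_\ell)$. By strong approximation, this extends to a smooth action of $\SL_2(\A_f)$. It is induced by the action on the tower of modular curves, which is defined over $F$. So if $\epsilon\in\bar\sS_\fm$ and $K(\fm')\subset gK(\fm)g^{-1}$, then $g\epsilon$ is represented by an element of $\bar\sS_{\fm'}$.

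\begin{lemma}\label{lem:inv}
The image $\bar\epsilon$ of any $\epsilon\in\bar\sS_\fm$ in the direct limit is fixed by $\SL_2(\A_f)$.
\end{lemma}
\begin{proof}
Since $\bar\epsilon$ is fixed by an open subgroup, it suffices to show that it is fixed by $\nu(F_v)$ for each $v$. Suppose that it is not fixed by $\nu(v^{-j}A_v)$, and let $h>j$.

Over $\bar\F_\ell$, decompose $\bar\epsilon$ under the pro-$p$ group $\nu(v^{-h}A_v)$. Some character $\lambda$ that occurs is non-trivial on $v^{-j}A_v$. For $u$ in a fixed open subgroup of $A_v^\times$, the element $\diag(u,u^{-1})$ fixes $\bar\epsilon$. So the character $x\mapsto\lambda(u^2x)$ also occurs. Two such characters are different if the values of $u^2$ differ modulo $v^{h-j}$. Their number therefore grows exponentially with $h$, also when $p=2$.

On the other hand, all translates of $\bar\epsilon$ by $\nu(v^{-h}A_v)$ come from $\bar\sS_{\fm v^{2h}}$. This space has dimension $O(h)$ by Proposition \ref{prop:bound}, a contradiction.
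\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key2}]
Let $\epsilon\in\bar\sS_\fm$, and suppose that $\bar\epsilon\ne0$. By Lemma \ref{lem:inv}, the subgroups $\Gamma(\fm')\cap\ker\epsilon$ form a basis of neighborhoods for a group topology on $\SL_2(F)$. The completion is a central extension
\[ 1\to\Z/\ell\Z\to\widetilde G\to\SL_2(\A_f)\to1, \]
and it contains $\SL_2(F)$ as a dense subgroup.

We use Moore's theorem \cite[\S12]{Moore} (see also \cite[\S2]{Serre}). Since the omitted place $\infty$ is non-archimedean, it says that a topological central extension of $\SL_2(\A_f)$ by a finite group splits if it splits over $\SL_2(F)$. Hence $\widetilde G\cong\SL_2(\A_f)\times\Z/\ell\Z$. The perfect group $\SL_2(F)$ cannot be dense in this product. Therefore $\bar\epsilon=0$.

Thus $\epsilon$ factors through a continuous character of $K(\fm)\cap\SL_2(\A_f)$. This group is topologically generated by pro-$p$ subgroups, so $\epsilon=0$.
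\end{proof}

\end{document}
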